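\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}\setlist{nosep}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}

\newtheorem{question}{Question}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Free-by-cyclic groups, $\Out(F_n)$, and products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated free-by-cyclic groups quasiisometrically embed in a finite product of trees. The only obstruction is a finite pattern of conjugacies between elements of product subgroups, modelled on Gersten's group. The same condition decides embeddability in finite products of hyperbolic spaces, in CAT(0) spaces, and in $L^1$. We also show that, unlike mapping class groups, $\Aut(F_n)$ for $n\ge3$ and $\Out(F_n)$ for $n\ge4$ quasiisometrically embed in none of these spaces.
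\end{abstract}
\maketitle

\section{Introduction}

A basic test of non-positive curvature for a group is whether its word metric can be read off from finitely many hyperbolic coordinates. In other words, one asks whether the group quasiisometrically embeds in a finite product of hyperbolic spaces or, better still, of trees. An embedding in a product of trees gives finite Assouad--Nagata dimension, as well as quasiisometric embeddings in a CAT(0) space and in $L^1$.

Embeddings in finite products of trees exist for hyperbolic groups \cite{BDS} and for graph manifold groups \cite{HS}, and their existence passes from peripheral subgroups to relatively hyperbolic groups \cite{MS}. For mapping class groups, Bestvina--Bromberg--Fujiwara turned the Masur--Minsky distance formula into an embedding in a finite product of hyperbolic spaces \cite{MM,BBF}, and Hume replaced the factors by trees \cite{Hume}. The classical negative example is the Heisenberg group \cite{Pauls,CK}, whose centre is distorted.

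Much less is known for groups built from automorphisms of free groups. Bestvina--Feighn adapted the strategy of \cite{BBF} to $\Out(F_n)$, and obtained an action on a finite product of hyperbolic spaces in which every exponentially growing element has positive translation length \cite{BF}. This left open the problem of whether $\Out(F_n)$ quasiisometrically embeds in such a product. As far as we know, the problem was also open for free-by-cyclic groups, with no negative example known.

In this paper, we solve the problem for all finitely generated free-by-cyclic groups, and for $\Out(F_n)$ when $n\ge4$. The answer is phrased in terms of the following configuration.

\begin{definition}\label{def:gersten}
A \emph{Gersten system} in a finitely generated group $G$ is a finite nonempty subset $\Sigma\subset G$ such that, for each $s\in\Sigma$, there are $a,b\in G$ and integers $p,q\ge1$ with the following properties.
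\begin{enumerate}
\item The elements $a$ and $b$ commute with $s$, and freely generate an undistorted subgroup of $G$.
\item Both $sa^p$ and $sa^{-q}$ are conjugate in $G$ to elements of $\Sigma$.
\end{enumerate}
\end{definition}

The model is Gersten's group \cite{Gersten}, which can be presented as
\[
\langle x,y,z,t\mid txt^{-1}=x,\ tyt^{-1}=yx,\ tzt^{-1}=zx^{-1}\rangle .
\]
Here $t$ commutes with $x$ and $yxy^{-1}$, and is conjugate to both $tx$ and $tx^{-1}$, so $\{t\}$ is a Gersten system. Our main result is the following.

\begin{theorem}\label{thm:main}
For a finitely generated free-by-cyclic group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ quasiisometrically embeds in a finite product of trees.
\item $G$ quasiisometrically embeds in a finite product of hyperbolic spaces.
\item $G$ quasiisometrically embeds in a CAT(0) space.
\item $G$ quasiisometrically embeds in $L^1$.
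\item $G$ has no Gersten system.
\end{enumerate}
\end{theorem}

No equivariance is required of the embeddings, and the target spaces need not be proper or finite-dimensional. The last condition reduces to a finite check on the linearly growing pieces of $G$; see Remark~\ref{rem:check}.

The closest earlier results concern coarse medians. Munro--Petyt showed that Gersten's group has no coarse median \cite{MP}. Bongiovanni--Ghosh--G\"ultepe--Hagen then showed that a free-by-cyclic group has one exactly when it is \emph{unbranched}, in which case it is quasiisometric to a finite-dimensional CAT(0) cube complex \cite{BGGH}. Coarse medians do not pass to quasiisometrically embedded subspaces, so these results say nothing about embeddings of branched groups. By Theorem~\ref{thm:main}, some branched groups embed and others do not.

For orbit maps of isometric actions on CAT(0) spaces, the obstruction is Gersten's original computation with translation lengths. The equivariant problem has a different answer, however. In Remark~\ref{rem:example} we give a branched group that satisfies the conditions of Theorem~\ref{thm:main} but has no action on a CAT(0) space with quasiisometrically embedded orbits.

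\medskip

Since the first four conditions of Theorem~\ref{thm:main} are geometric, so is the fifth.

\begin{corollary}
Among finitely generated free-by-cyclic groups, having a Gersten system is a quasiisometry invariant. Gersten's group is not quasiisometric to any CAT(0) space.
\end{corollary}

The obstruction applies to every finitely generated group, and this gives the result for automorphism groups.

\begin{theorem}\label{thm:out}
Let $G$ be $\Aut(F_n)$ with $n\ge3$, or $\Out(F_n)$ with $n\ge4$. Then $G$ does not quasiisometrically embed in any finite product of hyperbolic spaces, in any CAT(0) space, or in $L^1$.
\end{theorem}

In particular, by \cite{BBF}, these groups do not quasiisometrically embed in any mapping class group.

\medskip

Our construction of embeddings builds on an idea of Kudlinska--Petyt \cite{KP}. They prove that coning off the product subgroups of a polynomially growing free-by-cyclic group gives a quasitree. Their argument is an induction up the cyclic hierarchy. Each edge group is loxodromic at one end of its edge, so vertex spaces that are three edges apart have bounded projections to each other, and quasitrees for the vertex groups combine into a quasitree for the whole group. We run the same induction without coning anything off, which means carrying finitely many trees at once.

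At the bottom of the hierarchy, branching prevents projections from becoming bounded. There we use the absence of Gersten systems to make them decay exponentially instead, and then perturb them so that they vanish along a sparse set of edges.

For the converse, we combine Gersten's computation with the approximate-midpoint method, which goes back to Enflo \cite{Enflo} and is familiar from diamond graphs \cite{NR,LN}. The case of $L^1$ is reduced to Bourgain's theorem on trees in Hilbert space \cite{Bourgain}.

\subsection{Further questions}

The group $\Out(F_2)$ is virtually free, and $\Aut(F_2)$ is commensurable to a mapping class group, so both embed in finite products of trees. Theorem~\ref{thm:out} therefore leaves one case, which we do not settle.

\begin{question}
Does $\Out(F_3)$ quasiisometrically embed in a finite product of hyperbolic spaces?
\end{question}

For a free-by-cyclic group to be quasiisometric to a CAT(0) space, it is sufficient to be unbranched and necessary to have no Gersten system.

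\begin{question}
Which free-by-cyclic groups are quasiisometric to CAT(0) spaces?
\end{question}

\section{Preliminaries}

\subsection{Products of trees}

From now on, \emph{embeds} means \emph{quasiisometrically embeds}. We write $A\lesssim B$ if $A\le CB+C$ for a constant $C$ that is independent of the points and vertices under discussion.

We allow $\R$-trees as factors in products of trees. This is harmless, as every $\R$-tree is quasiisometric to a simplicial tree. A \emph{tree pseudometric} on a set is the pullback of the metric of an $\R$-tree under some map. Thus $(X,d)$ embeds in a finite product of trees if and only if some finite sum $D$ of tree pseudometrics satisfies $d\lesssim D\lesssim d$.

\begin{theorem}[Mackay--Sisto \cite{MS}]\label{thm:MS}
Let $G$ be a finitely generated group that is hyperbolic relative to $H_1,\dots,H_k$. If each $H_i$ embeds in a finite product of trees, then so does $G$.
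\end{theorem}

We shall also need a version of the counting functions of Brooks \cite{Brooks}.

\begin{lemma}\label{lem:brooks}
Let $R$ be a simplicial tree with a base vertex $o$, and let $B$ be a positive integer. Let $\mathcal L$ be a set of oriented lines in $R$, any two of which share at most $B$ edges. Given numbers $m_L\in[-M,M]$ for $L\in\mathcal L$, there is an $M$-Lipschitz function $\beta\colon R\to\R$ whose restriction to each $L$ is within $2BM$ of an affine function of slope $m_L$. If $o\in L$ and $m_L=0$, then $\beta$ vanishes on $L$.
\end{lemma}

\begin{proof}
An oriented segment of length $B+1$ lies in at most one $L\in\mathcal L$. Give it weight $\pm m_L$, according to its orientation, and give it weight zero if there is no such $L$. For a vertex $\xi$, let $\beta(\xi)$ be the total weight of the subsegments of $[o,\xi]$ of length $B+1$. Extend $\beta$ linearly over edges. It is $M$-Lipschitz, and the last assertion is clear.

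Let $z$ be the projection of $o$ to $L$, and let $\xi$ be a vertex of $L$. The subsegments of $[o,z]$ contribute a constant to $\beta(\xi)$. Those of $[z,\xi]$ contribute $\pm m_L\max\{d(z,\xi)-B,0\}$. There are at most $B$ others.
\end{proof}

\subsection{Free-by-cyclic groups}

A group is \emph{free-by-cyclic} if it has an epimorphism $\chi$ to $\Z$ whose kernel $F$ is free. If $F$ has finite rank, then the \emph{monodromy} is the outer automorphism of $F$ induced by an element of $\chi^{-1}(1)$. We call the group \emph{PG of degree $d$} if the lengths of conjugacy classes grow at most polynomially under the monodromy, with $d$ the largest degree that occurs. We call it \emph{UPG} if in addition the monodromy is unipotent on $H_1(F)$. Every PG group has a UPG subgroup of finite index, and a UPG group of degree zero is $F\times\Z$ \cite{BFH}.

\begin{proposition}[{\cite{Ghosh,DL,Linton}; see \cite[Proposition~2.2]{KP}}]\label{prop:relhyp}
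A finitely generated free-by-cyclic group is hyperbolic relative to finitely many PG subgroups.
\end{proposition}

If $F$ has finite rank and $H\le F$ is a finitely generated subgroup normalised by some $g\notin F$, then $\langle H,g\rangle$ is undistorted \cite[Lemma~4.1]{Mutanguha}. This applies to all the vertex groups below. Note that a Gersten system in an undistorted subgroup is also a Gersten system in the ambient group.

\subsection{Splittings of UPG groups}

In degree one we use the splitting of Andrew--Martino and Dahmani--Touikan.

\begin{proposition}[\cite{AM,DT}]\label{prop:linsplit}
A UPG group $G$ of degree one acts cocompactly on a bipartite tree, with black and white vertices, such that the following hold.
\begin{enumerate}
\item The stabiliser of a black vertex $u$ is $F_u\times\langle t_u\rangle$, where $F_u\le F$ is nonabelian of finite rank and $\chi(t_u)=1$.
\item The stabiliser of a white vertex is a maximal $\Z^2$-subgroup, and it fixes all incident edges. Distinct white vertices have distinct stabilisers.
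\item If $u$ and $u'$ are distinct neighbours of a white vertex, then $t_u\ne t_{u'}$.
\end{enumerate}
\end{proposition}

In particular, white vertices have uniformly bounded valence. In higher degree we use the topmost edge splitting, which originates in \cite{Macura}. The third item below is the property that drives the induction in \cite{KP}. It rests on \cite[Lemma~5.2]{KV} and \cite[Remark~4.6]{BGGH}.

\begin{proposition}[{\cite[\S2.4 and proof of Lemma~3.4]{KP}}]\label{prop:topsplit}
A UPG group $G$ of degree $d\ge2$ acts cocompactly on an oriented tree such that the following hold.
\begin{enumerate}
\item Each vertex group is $G_v=F_v\rtimes\langle t_v\rangle$, with $F_v\le F$ and $\chi(t_v)=1$. It is either infinite cyclic or UPG of degree less than $d$.
\item Each edge group is $G_e=\langle t_e\rangle$, with $\chi(t_e)=1$.
\item Each $G_v$ acts acylindrically on a tree $T_v$, possibly a point. If $v$ is the terminal vertex of $e$, then $t_e$ is loxodromic on $T_v$, and $G_e\cap G_{e'}=1$ for every other edge $e'$ at $v$.
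\end{enumerate}
\end{proposition}

\section{The UPG case}

This section is devoted to the following statement.

\begin{proposition}\label{prop:upg}
A UPG group with no Gersten system embeds in a finite product of trees.
\end{proposition}

\subsection{The construction}

We begin with a framework that covers both splittings. Let $T$ be a rooted simplicial tree, and write $\hat v$ for the parent of a vertex $v$. The \emph{depth} of a vertex is its distance from the root.

Suppose that each vertex $v$ carries a space $(X_v,d_v)$, which is either geodesic or the vertex set of a connected graph. Suppose that each non-root vertex also carries a nonempty subset $Y_v\subset X_v$ and a map $\iota\colon Y_v\to X_{\hat v}$, and that these maps are uniformly bilipschitz onto their images. At the root we set $Y_v=\emptyset$.

Let $X=\bigsqcup X_v$, with the natural map $p\colon X\to T$. A \emph{step} in $X$ is either a pair of points at distance at most one in some $X_v$, or a pair $\{y,\iota y\}$. Let $d(x,x')$ be the least number of steps needed to join $x$ to $x'$. We write $X^v$ for the union of the $X_w$ over all descendants $w$ of $v$, including $v$ itself. We assume given a \emph{height} function $\chi\colon X\to\R$ that changes by at most one along each step.

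A \emph{system of retractions} consists of the following maps, for each non-root vertex $v$, with uniform constants.
\begin{itemize}
\item A coarsely Lipschitz map $P_v\colon X_v\to Y_v$ that moves points of $Y_v$ a bounded distance.
\item For each child $w$ of $v$, a map $A_w\colon\iota(Y_w)\to Y_v$ at bounded distance from the restriction of $P_v$.
\end{itemize}
Given such a system, define $s_v\colon X^v\to Y_v$ for non-root $v$, and $r_v\colon X\to X_v\sqcup\{*\}$ for all $v$, by
\[
s_v=\begin{cases}P_v&\text{on }X_v,\\ A_w\,\iota\, s_w&\text{on }X^w,\end{cases}
\qquad\qquad
r_v=\begin{cases}\mathrm{id}&\text{on }X_v,\\ \iota\, s_w&\text{on }X^w,\\ *&\text{outside }X^v.\end{cases}
\]
Here $w$ ranges over the children of $v$. For $x\in X^v$, the point $s_vx$ is uniformly close to $P_vr_vx$. Hence
\begin{equation}\label{eq:move}
d(r_vx,r_{\hat v}x)\,\lesssim\, d_v(r_vx,Y_v).
\end{equation}

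For $x,x'\in X$, let $I(x,x')$ consist of the vertices of $[px,px']$, together with the parent of the shallowest of them if it has one.

\begin{lemma}\label{lem:lower}
Let $\delta_v$ be pseudometrics on the sets $X_v\sqcup\{*\}$. Suppose that the following hold for $a,b\in X_v$, uniformly in $v$.
\begin{enumerate}
\item If $v$ is not the root, then $d_v(a,Y_v)\lesssim\delta_v(a,*)$.
\item $\min\{d_v(a,b),\,d_v(a,Y_v)+d_v(b,Y_v)\}\lesssim\delta_v(a,b)+|\chi a-\chi b|$.
\item If $a,b\in\iota(Y_w)$ for a child $w$ of $v$, then $d_v(a,b)\lesssim\delta_v(a,b)+|\chi a-\chi b|$.
\end{enumerate}
Then for all $x,x'\in X$ we have
\[
d(x,x')\,\lesssim\sum_{v\in I(x,x')}\delta_v(r_vx,r_vx')+d_T(px,px')+|\chi x-\chi x'|.
\]
\end{lemma}

\begin{proof}
Call the right-hand side $S$, and let $m$ be the shallowest vertex of $[px,px']$. If $v\in(m,px]$, then $r_vx'=*$. Summing \eqref{eq:move} over these $v$ and using (1) gives $d(x,r_mx)\lesssim S$, since the additive errors are absorbed by $d_T(px,px')$. The same holds for $x'$. In particular, the heights of $r_mx$ and $r_mx'$ differ by $\lesssim S$.

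Now apply (2). If $d_m(r_mx,r_mx')\lesssim S$, then we are done. Otherwise $m$ is not the root, and both points are at distance $\lesssim S$ from $Y_m$. By \eqref{eq:move}, the points $r_{\hat m}x,r_{\hat m}x'\in\iota(Y_m)$ are then at distance $\lesssim S$ from $x$ and $x'$, respectively. By (3), they are at distance $\lesssim S$ from each other.
\end{proof}

The next lemma lets us gather infinitely many terms of this sum into a single tree.

\begin{lemma}\label{lem:stack}
Let $\mathcal U$ be a set of vertices of $T$. For each $u\in\mathcal U$, let $\rho_u$ be a map from $X$ to a pointed $\R$-tree $Z_u$ that sends $X\smallsetminus X^u$ to the basepoint. Suppose that $\rho_u$ is constant on $X^{u'}$ whenever $u'\in\mathcal U$ is a proper descendant of $u$. Then
\[
D(x,x')=\sum_{u\in\mathcal U}d_{Z_u}(\rho_ux,\rho_ux')
\]
is a tree pseudometric. If the maps $\rho_u$ send steps to uniformly bounded pairs, then $D\lesssim d$.
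\end{lemma}

\begin{proof}
If $u$ is the nearest proper ancestor of $u'$ in $\mathcal U$, glue the basepoint of $Z_{u'}$ to the point $\rho_u(X^{u'})\in Z_u$. Glue the remaining basepoints to a common point $o$. The result is an $\R$-tree. Map $x$ to $\rho_u(x)$, where $u\in\mathcal U$ is deepest with $x\in X^u$, or to $o$ if there is no such $u$. For every $u\in\mathcal U$, the closest point of $Z_u$ to the image of $x$ is $\rho_u(x)$. The pullback metric is therefore $D$.

A step contributes to at most two terms of $D$. One comes from the deepest $u\in\mathcal U$ for which $X^u$ contains both points, and one from a $u$ for which $X^u$ contains exactly one of them.
\end{proof}

\subsection{Linear growth}

Let $G$ act on a tree as in Proposition~\ref{prop:linsplit}. Consider a white vertex with stabiliser $E$, and let $a$ generate $E\cap F$. The elements $t_u$ of its neighbours are distinct points of the affine line $\{\chi=1\}$ in $E\otimes\R$, and they differ by powers of $a$. We say that $u$ lies \emph{between} $u'$ and $u''$ if all three are neighbours of one white vertex and $t_u$ lies strictly between $t_{u'}$ and $t_{u''}$ on this line.

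A \emph{convex weighting} is a $G$-invariant real function $\ell$ on the black vertices such that, at every white vertex, the function $t_u\mapsto\ell(u)$ on this finite subset of the line is strictly convex.

\begin{lemma}\label{lem:weights}
If no set of elements $t_u$ is a Gersten system, then $G$ has a convex weighting.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a nonempty $G$-invariant set of black vertices. We claim that some $u\in\mathcal S$ does not lie between two members of $\mathcal S$. If not, then for each $u\in\mathcal S$ there are a nontrivial $a\in F_u$ and $p,q\ge1$ such that $t_ua^p=t_{u'}$ and $t_ua^{-q}=t_{u''}$, with $u',u''\in\mathcal S$. Choose $b\in F_u$ not commuting with $a$. The subgroup $\langle a,b\rangle$ is free of rank two, and it is undistorted in $F_u\times\langle t_u\rangle$ and hence in $G$. Thus orbit representatives of $\mathcal S$ give a Gersten system, which proves the claim.

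Applying the claim repeatedly, list the orbits of black vertices as $O_1,\dots,O_k$ so that no member of $O_i$ lies between two members of $O_i\cup\dots\cup O_k$. Set $\ell=N^{-i}$ on $O_i$. If $u$ lies between $u'$ and $u''$, then one of $\ell(u')$ and $\ell(u'')$ is at least $N\ell(u)$. There are finitely many orbits of such triples, so $\ell$ is a convex weighting for large $N$.
\end{proof}

\begin{proposition}\label{prop:linear}
If $G$ has a convex weighting, then it embeds in a finite product of trees.
\end{proposition}

\begin{proof}
Root the Bass--Serre tree at a black vertex. Let $T$ be the rooted tree on the black vertices in which $\hat u$ is the nearest black proper ancestor of $u$. For non-root $u$, let $E_u$ be the stabiliser of the white vertex between $u$ and $\hat u$, and put $V_u=E_u\otimes\R$. Call $u$ and $u'$ \emph{partners} if $E_u=E_{u'}$. Each class of partners has at most $N$ members, for some $N$, and we number its members from $1$ upwards.

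Equivariantly choose Cayley trees $R_u$ for the groups $F_u$. Let $X_u=R_u\times\R$, with the $\ell^1$ metric. The second coordinate is the height, and $G$ acts on heights through $\chi$. Each white neighbour of $u$, with stabiliser $E$, determines a line in $R_u$, namely the axis of $E\cap F$. These are axes of distinct maximal cyclic subgroups in finitely many conjugacy classes, so any two of them share at most $B$ edges, for some $B$.

For non-root $u$, let $L_u\subset R_u$ and $L_u'\subset R_{\hat u}$ be the lines given by $E_u$. Put $Y_u=L_u\times\R$, and let $\iota\colon Y_u\to L'_u\times\R$ be the gluing map of the splitting, chosen to be affine and to preserve heights. Both planes are affine spaces over $V_u$. The resulting space $X$ is quasiisometric to $G$.

Let $Z_u$ be obtained from $R_u$ by collapsing $L_u$ to a basepoint $*$. At the root, let $Z_u=R_u$, with any basepoint. Let $\delta_u$ be the pullback to $X_u\sqcup\{*\}$ of the metric of $Z_u$. Conditions (1) and (2) of Lemma~\ref{lem:lower} are immediate. Condition (3) holds because at most $B$ edges of each $L'_w$ are collapsed.

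\medskip

\emph{Systems of retractions.}
Suppose we are given linear functionals $\mu_w\colon V_w\to\R$ with $\mu_w(t_{\hat w})=1$, which agree for partners and lie in finitely many $G$-orbits. On $L'_w\times\R$, the functional $\mu_w$ is the change in height plus some multiple $m_w$ of the displacement along $L'_w$. For non-root $u$, apply Lemma~\ref{lem:brooks} to $R_u$, based on $L_u$, with slope $0$ on $L_u$ and slope $m_w$ on $L'_w$ for each child $w$. Using the resulting function $\beta_u$, set
\[
P_u(\xi,h)=\big(\mathrm{proj}_{L_u}(\xi),\,h+\beta_u(\xi)\big).
\]
On $L'_w\times\R$, this is uniformly close to an affine map $A_w$ with linear part $g\mapsto\mu_w(g)\,t_u$. We thus have a system of retractions.

If $u_{i+1}$ is a child of $u_i$ for $1\le i<j$, then the composite affine map $Y_{u_j}\to Y_{u_1}$ has linear part
\begin{equation}\label{eq:product}
g\,\longmapsto\,\mu_{u_j}(g)\,\prod_{i=2}^{j-1}\mu_{u_i}(t_{u_i})\cdot t_{u_1}.
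\end{equation}

We first choose the \emph{standard} functionals. Let $\ell$ be a convex weighting. By strict convexity, there is a linear functional $\lambda_w$ on $V_w$ with $\lambda_w(t_{\hat w})=\ell(\hat w)$, and with $\lambda_w(t_{w'})<\ell(w')$ for all $w'$ in the partner class of $w$. We can take these to agree for partners and to lie in finitely many orbits. After adding a large constant to $\ell$, and the same multiple of $\chi$ to each $\lambda_w$, all of these values are positive. Put $\mu_w=\lambda_w/\ell(\hat w)$. There is then $\theta\in(0,1)$ such that
\[
|\mu_w(t_w)|\,\le\,\theta\,\ell(w)/\ell(\hat w)\qquad\text{for all }w.
\]
We write $s_u$ and $r_u$ for the maps of the standard system.

Next, let $K\ge4$ be a large integer, to be fixed at the end. Give each vertex $u$ of depth at least two a \emph{colour}, consisting of its depth modulo $K$ and the number of $\hat u$ in its partner class. Let $\mathcal U_c$ be the set of vertices of colour $c$.

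For each colour $c$ we modify the standard functionals as follows. If $k$ is the parent of a vertex of colour $c$, then on the partner class of $k$ we use the functional $\mu^c_k$ with
\[
\mu_k^c(t_{\hat k})=1\qquad\text{and}\qquad\mu^c_k(t_k)=0.
\]
It exists because $t_k$ and $t_{\hat k}$ are linearly independent, and each partner class contains at most one such $k$. All other functionals are unchanged. If no child of $u$ is affected, then we also keep $P_u$ and the maps $A_w$ of the children of $u$. Write $s^c_u$ and $r^c_u$ for the resulting maps. The vertices of depth zero and of depth one form two further colours, for which we use the standard system.

The modified functionals lie in finitely many orbits that do not depend on $K$. In particular, $|\mu^c_w(t_w)|\le\Lambda\,\ell(w)/\ell(\hat w)$ for some $\Lambda\ge1$ independent of $K$. At most one of any $K$ consecutive factors in \eqref{eq:product} is modified, and the ratios of weights telescope. Take $K$ large enough that $\Lambda/\theta\le\theta^{-K/2}$. In each of our systems, the map \eqref{eq:product} then has norm at most $C\theta^{j/2}$. Here and below, $C$ denotes constants independent of $K$.

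If a step has its shallower point in $X_v$, then $s_v$ sends it to a uniformly bounded pair. We conclude that the following holds in each system.
\begin{itemize}
\item[($\dagger$)] If a step in $X^w$ has its shallower point $j$ levels below $w$, then $s_w$ sends it to a pair at distance at most $C\theta^{j/2}$.
\end{itemize}

\medskip

\emph{The trees.}
For $u\in\mathcal U_c$, let $\rho_u\colon X\to Z_u$ be induced by $r^c_u$. Suppose that $u'\in\mathcal U_c$ is a proper descendant of $u$, and let $k$ be the parent of $u'$. The map $s^c_k$ sends $X^{u'}$ into a line of direction $t_k$. Since $\mu^c_k(t_k)=0$, the map $s^c_{\hat k}$ is constant on $X^{u'}$. As $\hat k$ is a proper descendant of $u$, the map $\rho_u$ is also constant on $X^{u'}$. By Lemma~\ref{lem:stack} and ($\dagger$),
\[
D_c(x,x')=\sum_{u\in\mathcal U_c}\delta_u(r^c_ux,r^c_ux')
\]
is a tree pseudometric with $D_c\lesssim d$.

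\medskip

\emph{The lower bound.}
We compare the modified systems with the standard one. If the parent of $w$ has colour $c$, define $\varepsilon_w\colon X\to V_w$ to be $s^c_w-s_w$ on $X^w$, and zero elsewhere. It vanishes on $X_v$ whenever $v$ is at most $K-4$ levels below $w$. Each vertex has at most one ancestor at each depth, so by ($\dagger$) the total change of all the $\varepsilon_w$ along one step is at most $C\sum_{j\ge K-4}\theta^{j/2}$. Hence
\begin{equation}\label{eq:error}
\sum_w|\varepsilon_w(x)-\varepsilon_w(x')|\,\le\, C\theta^{K/2}d(x,x').
\end{equation}

Let $u$ have colour $c$. We claim that
\[
\delta_u(r_ux,r_ux')\,\le\,\delta_u(r^c_ux,r^c_ux')+B+C\sum_{\hat w=u}|\varepsilon_w(x)-\varepsilon_w(x')|.
\]
If $x,x'\in X^w$ for a single child $w$, then both values of $\delta_u$ are distances along $L'_w$, reduced by at most $B$. These two distances differ by at most $C|\varepsilon_w(x)-\varepsilon_w(x')|$. In all other cases, each $\varepsilon_w$ in the sum vanishes at one of the two points, and the claim is the triangle inequality.

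Sum the claim over $u\in I(x,x')$, a set of at most $d_T(px,px')+2$ vertices. By \eqref{eq:error}, and Lemma~\ref{lem:lower} for the standard system,
\[
d(x,x')\,\le\, C\Big(\sum_cD_c(x,x')+d_T(px,px')+|\chi x-\chi x'|+1\Big)+C\theta^{K/2}d(x,x').
\]
Fix $K$ so that $C\theta^{K/2}<\frac12$. There are finitely many colours. Both $d_T(px,px')$ and $|\chi x-\chi x'|$ are tree pseudometrics bounded above by $d$, so this completes the proof.
\end{proof}

\subsection{Superlinear growth}

To apply Lemma~\ref{lem:stack} to the topmost edge splitting, we need tree coordinates on a vertex space that collapse a given edge space. We obtain them from arbitrary coordinates by a Whitney decomposition.

\begin{lemma}\label{lem:collapse}
Let $W$ be the vertex set of a connected graph, and suppose that $W$ embeds in a product of $N$ trees. Let $\chi\colon W\to\R$ be $1$-Lipschitz, and let $Y\subset W$ be a nonempty subset on which $\chi$ is bilipschitz. Then there are $6(N+1)$ Lipschitz maps from $W$ to pointed trees, each sending $Y$ to the basepoint, such that the sum $\delta$ of their pseudometrics satisfies
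\[
\min\{d(a,b),\,d(a,Y)+d(b,Y)\}\,\lesssim\,\delta(a,b).
\]
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_N$ be the coordinates of the embedding. They are Lipschitz because $W$ is uniformly discrete. For integers $j\ge0$ and $k$, define a $1$-Lipschitz function vanishing on $Y$ by
\[
\varphi_{jk}(z)=\max\Big\{0,\ \min\big\{d(z,Y)-2^{j-1},\ \ 2^{j+2}-d(z,Y),\ \ 2^j-|\chi z-k2^j|\big\}\Big\}.
\]
Its support has diameter at most $C2^j$, by the assumption on $\chi|_Y$. Discard the functions that vanish identically, and choose a point $z_{jk}$ in the support of each of the others.

Base the $i$th tree at $f_i(z_{jk})$. Let $f_{ijk}(z)$ be the closest point to $f_i(z)$ in the ball of radius $C'\varphi_{jk}(z)$ about the basepoint. We take $C'$ large enough that $f_{ijk}(z)=f_i(z)$ whenever $\varphi_{jk}(z)\ge2^{j-2}$. The maps $f_{ijk}$ are uniformly Lipschitz. Also set $f_{0jk}=\varphi_{jk}$, regarded as a map to a ray based at $0$.

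Fix $i\in\{0,\dots,N\}$, the class of $j$ modulo $3$, and the class of $k$ modulo $2$. The corresponding functions $\varphi_{jk}$ have disjoint supports, so the maps $f_{ijk}$ combine into a Lipschitz map to the wedge of their targets. This gives $6(N+1)$ maps.

For the inequality, we may assume that $d(a,Y)\ge d(b,Y)$ and $a\notin Y$. Choose $j$ and $k$ with $2^j\le d(a,Y)<2^{j+1}$ and $|\chi a-k2^j|\le2^{j-1}$. Then $\varphi_{jk}(a)\ge2^{j-1}$. If $\varphi_{jk}(b)\ge2^{j-2}$, then each $f_{ijk}$ with $i\ge1$ agrees with $f_i$ at both points, so $d(a,b)\lesssim\delta(a,b)$. Otherwise $\delta(a,b)\ge2^{j-2}\ge\frac1{16}(d(a,Y)+d(b,Y))$.
\end{proof}

\begin{proposition}\label{prop:superlinear}
Let $G$ act on a tree $T$ as in Proposition~\ref{prop:topsplit}. If every vertex group embeds in a finite product of trees, then so does $G$.
\end{proposition}

\begin{proof}
Choose a root for $T$. Let $X_v\subset G$ be the coset corresponding to $v$, with a word metric for which $\chi$ is $1$-Lipschitz. For each edge $e$ at $v$, equivariantly choose a $G_e$-orbit $X_{v,e}\subset X_v$. Since $\chi(t_e)=1$, the map $\chi\colon X_{v,e}\to\Z$ is a bilipschitz bijection. If $e$ joins $v$ to $\hat v$, then let $Y_v=X_{v,e}$, and let $\iota\colon X_{v,e}\to X_{\hat v,e}$ be the bijection that preserves heights. The resulting space $X$ is quasiisometric to $G$. All constants below are uniform, because $G$ acts cocompactly on $T$.

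Fix a non-root vertex $v$, let $e$ be the edge to its parent, and let $\pi\colon X_v\to T_v$ be an orbit map. Let $\mathcal L$ be the set of axes in $T_v$ of those $t_{e'}$, for $e'$ incident to $v$, that are loxodromic. By acylindricity, distinct members of $\mathcal L$ have uniformly bounded overlap, and two elements with the same axis have a common power; compare \cite[Lemma~2.6]{KP}. So if $v$ is the terminal vertex of $e'$, then $t_{e'}$ has an axis that is not shared with any other edge at $v$. Each set $\pi(X_{v,e'})$ is either uniformly bounded or follows the axis of $t_{e'}$ at a uniformly bounded distance.

We use Lemma~\ref{lem:brooks} to build a Lipschitz function $q\colon X_v\to\R$. In the following two cases, equalities hold up to a uniformly bounded error.
\begin{itemize}
\item Suppose that $v$ is the terminal vertex of $e$. Give the axis of $t_e$ slope the reciprocal of the translation length of $t_e$, and give all other lines slope zero. Let $q=\beta\pi$. After adding a constant, $q=\chi$ on $Y_v$, and $q$ is constant on every other $X_{v,e'}$.
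\item Suppose that $v$ is the initial vertex of $e$. For each $e'$ with terminal vertex $v$, give the axis of $t_{e'}$ slope the reciprocal of its translation length. Give all other lines slope zero, and let $q=\chi-\beta\pi$. After adding a constant, $q=\chi$ on $Y_v$, and $q$ is constant on $X_{v,e'}$ whenever $v$ is the terminal vertex of $e'$.
\end{itemize}
Let $P_v(x)$ be the point of $Y_v$ at height $\lfloor q(x)\rfloor$. Let $w$ be a child of $v$. If $v$ is the initial vertex of both $e$ and the edge $vw$, then let $A_w$ be the restriction of $P_v$. In every other case we can, and do, take $A_w$ to be constant.

Now let $w'$ be a child of $w$. The edge $vw$ has only one initial vertex, so at least one of $A_w$ and $A_{w'}$ is constant. Hence $s_v$ is constant on $X^{w'}$. It follows that, for every vertex $u$, the map $r_u$ is constant on $X^{u'}$ whenever $u'$ is at least three levels below $u$. This is the analogue of \cite[Lemma~3.5]{KP}. It also follows that $r_u$ sends steps in $X^u$ to uniformly bounded pairs, since only boundedly many maps are composed before the result becomes constant.

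Apply Lemma~\ref{lem:collapse} to each pair $(X_v,Y_v)$. At the root, use the coordinates of the given embedding instead. After adding constant maps, we obtain the same number of maps $g_{v,1},\dots,g_{v,N}$ for every $v$. We send $*$ to the basepoints, and let $\delta_v$ be the sum of their pseudometrics. Conditions (1) and (2) of Lemma~\ref{lem:lower} follow from Lemma~\ref{lem:collapse}. Condition (3) holds because $\chi$ is bilipschitz on $\iota(Y_w)$.

For each $i$, and each class of depths modulo three, Lemma~\ref{lem:stack} applies to the maps $g_{v,i}\,r_v$. This gives $3N$ tree pseudometrics, each $\lesssim d$, whose sum is $\sum_v\delta_v(r_vx,r_vx')$. Lemma~\ref{lem:lower} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upg}]
We induct on the degree. The statement is clear for $\Z$ and for $F\times\Z$. In degree one, it follows from Lemma~\ref{lem:weights} and Proposition~\ref{prop:linear}. In higher degree, the vertex groups of Proposition~\ref{prop:topsplit} are undistorted, so they have no Gersten systems. By induction they embed in finite products of trees, and Proposition~\ref{prop:superlinear} applies.
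\end{proof}

\section{The obstruction}

Throughout this section, $G$ is any finitely generated group with a Gersten system $\Sigma$, and $f$ is a quasiisometric embedding of $G$ in a metric space. Let $\rho(x,y)$ be the distance from $f(x)$ to $f(y)$.

Although $G$ does not act on the target, there is a substitute for translation length. For $g\in G$, the sequence $N_g(n)=\sup_{x\in G}\rho(x,xg^n)$ is finite and subadditive, so we can define
\[
\|g\|\,=\,\lim_{n\to\infty}\frac{N_g(n)}n\,=\,\inf_{n\ge1}\frac{N_g(n)}n.
\]
Right multiplication by a fixed element moves all points a bounded $\rho$-distance, so $\|\cdot\|$ is invariant under conjugation. Moreover $\|g^k\|=|k|\,\|g\|$, and $\|gh\|\le\|g\|+\|h\|$ whenever $g$ and $h$ commute.

\begin{lemma}\label{lem:extremal}
There exist $s,a,b\in G$ such that $a$ and $b$ commute with $s$ and freely generate an undistorted subgroup, and such that $\|sa\|,\|sa^{-1}\|\le\|s\|$. Moreover, $\|s\|>0$.
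\end{lemma}

\begin{proof}
Choose $s_0\in\Sigma$ with $\|s_0\|$ maximal, and let $a_0,b,p,q$ be as in Definition~\ref{def:gersten}. Then $\|s_0a_0^p\|$ and $\|s_0a_0^{-q}\|$ are at most $\|s_0\|$. Put $s=s_0^{p+q}$ and $a=a_0^{pq}$. The inequalities follow from
\[
sa=(s_0a_0^p)^q\,s_0^p\qquad\text{and}\qquad sa^{-1}=(s_0a_0^{-q})^p\,s_0^q .
\]
Since $\langle a\rangle$ is undistorted, $0<\|a^2\|\le\|sa\|+\|sa^{-1}\|\le2\|s\|$.
\end{proof}

We fix these elements and write $M=\|s\|$.

\begin{proposition}\label{prop:cat0}
The target of $f$ is neither a CAT(0) space nor a finite product of hyperbolic spaces.
\end{proposition}

\begin{proof}
Choose $x_n$ with $\rho(x_n,x_ns^{2n})\ge2nM-1$, and consider the quadrilateral
\[
x_n,\qquad x_n(sa)^n,\qquad x_ns^{2n},\qquad x_n(sa^{-1})^n.
\]
Since $(sa)^n(sa^{-1})^n=s^{2n}$, each side has $\rho$-length at most $nM+o(n)$. One diagonal has length at least $2nM-1$. The endpoints of the other differ by $a^{2n}$, so for some $c>0$ its length is at least $cn$ for all large $n$.

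In a CAT(0) space, the sum of the squares of the diagonals of a quadrilateral is at most the sum of the squares of its sides. Four points of a hyperbolic space embed in a tree with bounded additive error. In a finite product of hyperbolic spaces, which we may give the $\ell^2$ metric, our quadrilaterals therefore satisfy the same inequality up to an error of $O(n)$. In either case
\[
4M^2n^2+c^2n^2\,\le\,4M^2n^2+o(n^2),
\]
which is absurd.
\end{proof}

Midpoints in $L^1$ are far from unique, so a single quadrilateral gives no contradiction there. We use the branching in $\langle a,b\rangle$ instead. Recall that a \emph{cut} is a pseudometric of the form $|1_U(x)-1_U(y)|$. On a finite set, the pseudometrics induced by maps to $L^1$ are the nonnegative combinations of cuts \cite{DezaLaurent}. They form a closed convex cone.

\begin{proposition}\label{prop:L1}
The target of $f$ is not $L^1$.
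\end{proposition}

\begin{proof}
Suppose that it is. We first average $\rho$ along $s$. Choose $x_m$ with $\rho(x_m,x_ms^m)\ge mM-1$. Let $\bar\rho$ be a pointwise subsequential limit of the pseudometrics
\[
(y,z)\,\longmapsto\,\frac1m\sum_{k=0}^{m-1}\rho(x_ms^ky,\,x_ms^kz).
\]
It satisfies the same quasiisometry bounds as $\rho$, as well as $\bar\rho(y,yg^n)\le N_g(n)$ for all $y$ and $g$. It is invariant under left multiplication by $s$.

Fix $n$, and split the sum $\sum_{k<m}\rho(x_ms^k,x_ms^{k+n})$ according to the class of $k$ modulo $n$. By the triangle inequality, each class contributes at least $mM-O(n)$. Hence $\bar\rho(1,s^n)\ge nM$. If $y$ commutes with $s$, then invariance gives
\[
k\,\bar\rho(y,ys^n)\,\ge\,\bar\rho(y,ys^{kn})\,\ge\, knM-2\bar\rho(1,y)
\]
for all $k$. Thus $nM\le\bar\rho(y,ys^n)\le N_s(n)$ for every such $y$.

\medskip

Next we rescale. Let $\Gamma$ be the free group on $\alpha$ and $\gamma$, with its word metric. Define $\phi_n\colon\Gamma\to\langle a,b\rangle$ by $\alpha\mapsto a^n$ and $\gamma\mapsto ba^nb^{-1}$. The length of $\phi_n(v)$ in $\langle a,b\rangle$ is at least $n|v|$. Let $\rho_\infty$ be a pointwise subsequential limit of the pseudometrics
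\[
\big((v,k),(v',k')\big)\,\longmapsto\,\frac1{nM}\,\bar\rho\big(\phi_n(v)s^{nk},\,\phi_n(v')s^{nk'}\big)
\]
on $\Gamma\times\Z$. On each finite set it is a nonnegative combination of cuts. Call a move from $(v,k)$ to $(v',k+1)$ \emph{rising} if $d(v,v')\le1$. There is $c>0$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\rho_\infty((v,k),(v,k'))=|k-k'|$, by the previous paragraph.
\item Every rising move has length at most one, by (a) and Lemma~\ref{lem:extremal}.
\item $\rho_\infty((v,k),(v',k))\ge c\,d(v,v')$, because $\langle a,b\rangle$ is undistorted.
\end{enumerate}

\medskip

Fix an integer $R\ge1$, and let $\Delta=\{(v,k):|v|+|k|\le2R\}$. Write $\rho_\infty|_\Delta$ as a sum of cuts with weights $w_U>0$, where each $U$ is a proper subset of $\Delta$ containing the top point $(1,2R)$.

Every point of $\Delta$, and every rising move in $\Delta$, lies on a path in $\Delta$ of $4R$ rising moves from $(1,-2R)$ to $(1,2R)$. By (a) and (b), the length of such a path equals the distance between its ends. Hence the path crosses each of our cuts once if that cut separates the ends, and otherwise does not cross it at all. Since each $U$ is proper, every cut separates the ends. It follows that $\sum w_U=4R$, and that no rising move in $\Delta$ leaves $U$.

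For $|v|\le R$, let $h_U(v)$ be the number of integers $k\in[-R,R]$ with $(v,k)\in U$. Since rising moves do not leave $U$, the function $h_U$ is $1$-Lipschitz. For the same reason, the number of $k\in[-R,R]$ for which $U$ separates $(v,k)$ from $(v',k)$ is exactly $|h_U(v)-h_U(v')|$. Summing (c) over these values of $k$ gives
\[
\sum_U\frac{w_U}{4R}\,|h_U(v)-h_U(v')|\,\ge\,\frac{2R+1}{4R}\,c\,d(v,v').
\]
The numbers $w_U/4R$ sum to one, so by the Cauchy--Schwarz inequality,
\[
\frac c2\,d(v,v')\,\le\,\Big(\sum_U\frac{w_U}{4R}\,|h_U(v)-h_U(v')|^2\Big)^{1/2}\le\, d(v,v').
\]
Thus every ball in $\Gamma$ admits a bilipschitz embedding in Hilbert space with distortion at most $2/c$. These balls contain isometric copies of complete binary trees of arbitrarily large depth, whose Hilbert distortion tends to infinity \cite{Bourgain}. This is the desired contradiction.
\end{proof}

\section{The general case}

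We can now assemble the classification.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Trees are hyperbolic. A finite product of trees is CAT(0) in the $\ell^2$ metric, and in the $\ell^1$ metric its countable subsets embed isometrically in $L^1$. Thus (1) implies (2), (3) and (4). Each of these implies (5), by Propositions~\ref{prop:cat0} and~\ref{prop:L1}.

Suppose that (5) holds. By Proposition~\ref{prop:relhyp}, the group $G$ is hyperbolic relative to PG subgroups $H_1,\dots,H_k$. Peripheral subgroups are undistorted, so a finite-index UPG subgroup of $H_i$ has no Gersten system. By Proposition~\ref{prop:upg}, each $H_i$ embeds in a finite product of trees. Theorem~\ref{thm:MS} now gives (1).
\end{proof}

\begin{remark}\label{rem:check}
Condition (5) is used only to find convex weightings. Hence $G$ satisfies the conditions of Theorem~\ref{thm:main} if and only if each degree-one group at the bottom of the hierarchies of its peripheral subgroups has a convex weighting. Given the splittings, this is a finite system of strict linear inequalities.
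\end{remark}

\begin{remark}\label{rem:example}
The embeddings cannot in general be made equivariant. Let
\[
G=\langle x,y,z,t\mid txt^{-1}=x,\ tyt^{-1}=yx^4,\ tzt^{-1}=x^{-1}zx^2\rangle,
\]
so that $y^{-1}ty=x^4t$ and $z^{-1}(xt)z=x^2t$. The splitting of Proposition~\ref{prop:linsplit} has one white vertex, with group $\langle x,t\rangle$, and two black vertices. In the Bass--Serre tree, the four neighbours of the white vertex have central elements $x^kt$ for $k=0,1,2,4$. The values $3,1,1,3$ give a convex weighting, so $G$ embeds in a finite product of trees.

Now suppose that $G$ acts isometrically on a CAT(0) space with quasiisometrically embedded orbits. By the quadrilateral inequality, stable translation length extends to a norm on $\langle x,t\rangle\otimes\R$ that satisfies the parallelogram inequality, and hence is Euclidean. The squared length of $x^kt$ is then a nonconstant quadratic function of $k$. It must be symmetric about both $2$ and $\frac32$, which is impossible.
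\end{remark}

\subsection{Automorphism groups of free groups}

Let $F_3=\langle x,y,z\rangle$, and write $\ad_g$ for conjugation by $g$. Following Gersten, define $t\in\Aut(F_3)$ by $x\mapsto x$, $y\mapsto yx$ and $z\mapsto zx^{-1}$. Put $a=\ad_x$ and $b=\ad_{yxy^{-1}}$. Then $a$ and $b$ commute with $t$, and
\begin{equation}\label{eq:conj}
\ad_y^{-1}\,t\,\ad_y=ta,\qquad\qquad\ad_z^{-1}\,t\,\ad_z=ta^{-1}.
\end{equation}
We extend these automorphisms to $F_n$ by fixing the remaining basis elements. To obtain a Gersten system, we need only control distortion. The map used below is a version of the retraction of Handel--Mosher \cite{HM}.

\begin{lemma}\label{lem:undistorted}
The elements $a$ and $b$ freely generate an undistorted subgroup of $\Aut(F_n)$ for $n\ge3$, and of $\Out(F_n)$ for $n\ge4$.
\end{lemma}

\begin{proof}
The natural homomorphism $\Aut(F_n)\to\Out(F_{n+1})$ is Lipschitz, so it is enough to treat $\Out(F_n)$ for $n\ge4$. Let $F_2=\langle x,y\rangle$, and let $w$ be the fourth basis element.

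Let $\mathcal K$ be the $1$-skeleton of the spine of Outer space \cite{CV}. Its vertices are minimal free simplicial $F_n$-trees up to equivariant homeomorphism, and its edges correspond to collapse maps. Let $\mathcal K'$ be the analogous graph of minimal free simplicial $F_2$-trees with a basepoint \cite{HV}. Both graphs are connected, and $\Out(F_n)$ and $\Aut(F_2)$, respectively, act on them properly and cocompactly.

Send a vertex $S$ of $\mathcal K$ to the minimal $F_2$-subtree of $S$, based at the projection to it of the attracting end of $w$. A collapse map restricts to a collapse map of minimal subtrees, and it respects this projection. So we obtain a $1$-Lipschitz map $\mathcal K\to\mathcal K'$. It is equivariant with respect to all automorphisms that preserve $F_2$ and fix $w$, including $a$ and $b$. It therefore suffices to show that the inner automorphisms by $H=\langle x,yxy^{-1}\rangle$ form an undistorted subgroup of $\Aut(F_2)$.

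An index-two subgroup of $\Aut(F_2)$ is the pure mapping class group of a twice-punctured torus, with inner automorphisms acting by pushing the second puncture. The group $H$ is the fundamental group of the pair of pants obtained by cutting the once-punctured torus along the curve $x$. Its point-pushing maps lie in the stabiliser of this oriented curve, which is undistorted by the distance formula \cite{MM}. Cutting along the curve defines a homomorphism from the stabiliser to the pure mapping class group of a four-punctured sphere. By the Birman exact sequence, this restricts to an isomorphism on $H$. Hence $H$ is a retract of the stabiliser, and so is undistorted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
By \eqref{eq:conj} and Lemma~\ref{lem:undistorted}, the set $\{t\}$ is a Gersten system in $G$. Now apply Propositions~\ref{prop:cat0} and~\ref{prop:L1}.
\end{proof}

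{\footnotesize
\begin{thebibliography}{BGGH}

\bibitem[AM22]{AM} N.~Andrew and A.~Martino. Free-by-cyclic groups, automorphisms and actions on nearly canonical trees. \emph{J. Algebra} 604 (2022).

\bibitem[BBF15]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem[BF14]{BF} M.~Bestvina and M.~Feighn. Subfactor projections. \emph{J. Topol.} 7 (2014).

\bibitem[BFH]{BFH} M.~Bestvina, M.~Feighn and M.~Handel. The Tits alternative for $\Out(F_n)$, I and II. \emph{Ann. of Math.} 151 (2000) and 161 (2005).

\bibitem[BGGH]{BGGH} E.~Bongiovanni, P.~Ghosh, F.~G\"ultepe and M.~Hagen. Characterizing hierarchically hyperbolic free by cyclic groups. Preprint, 2025.

\bibitem[Bou86]{Bourgain} J.~Bourgain. The metrical interpretation of superreflexivity in Banach spaces. \emph{Israel J. Math.} 56 (1986).

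\bibitem[Bro81]{Brooks} R.~Brooks. Some remarks on bounded cohomology. In \emph{Riemann surfaces and related topics}, Ann. of Math. Stud. 97 (1981).

\bibitem[BDS07]{BDS} S.~Buyalo, A.~Dranishnikov and V.~Schroeder. Embedding of hyperbolic groups into products of binary trees. \emph{Invent. Math.} 169 (2007).

\bibitem[CK10]{CK} J.~Cheeger and B.~Kleiner. Differentiating maps into $L^1$, and the geometry of BV functions. \emph{Ann. of Math.} 171 (2010).

\bibitem[CV86]{CV} M.~Culler and K.~Vogtmann. Moduli of graphs and automorphisms of free groups. \emph{Invent. Math.} 84 (1986).

\bibitem[DL22]{DL} F.~Dahmani and R.~Li. Relative hyperbolicity for automorphisms of free products and free groups. \emph{J. Topol. Anal.} 14 (2022).

\bibitem[DT]{DT} F.~Dahmani and N.~Touikan. Unipotent linear suspensions of free groups. Preprint, 2023.

\bibitem[DL97]{DezaLaurent} M.~Deza and M.~Laurent. \emph{Geometry of cuts and metrics}. Springer, 1997.

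\bibitem[Enf69]{Enflo} P.~Enflo. On the nonexistence of uniform homeomorphisms between $L_p$-spaces. \emph{Ark. Mat.} 8 (1969).

\bibitem[Ger94]{Gersten} S.~M. Gersten. The automorphism group of a free group is not a CAT(0) group. \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem[Gho23]{Ghosh} P.~Ghosh. Relative hyperbolicity of free-by-cyclic extensions. \emph{Compos. Math.} 159 (2023).

\bibitem[HM13]{HM} M.~Handel and L.~Mosher. Lipschitz retraction and distortion for subgroups of $\Out(F_n)$. \emph{Geom. Topol.} 17 (2013).

\bibitem[HV98]{HV} A.~Hatcher and K.~Vogtmann. Cerf theory for graphs. \emph{J. London Math. Soc.} 58 (1998).

\bibitem[Hum17]{Hume} D.~Hume. Embedding mapping class groups into a finite product of trees. \emph{Groups Geom. Dyn.} 11 (2017).

\bibitem[HS13]{HS} D.~Hume and A.~Sisto. Embedding universal covers of graph manifolds in products of trees. \emph{Proc. Amer. Math. Soc.} 141 (2013).

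\bibitem[KP25]{KP} M.~Kudlinska and H.~Petyt. Largest acylindrical actions of free-by-cyclic groups. arXiv:2512.05293.

\bibitem[KV]{KV} M.~Kudlinska and M.~Valiunas. Free-by-cyclic groups are equationally Noetherian. Preprint, 2024.

\bibitem[LN04]{LN} J.~R. Lee and A.~Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem[Lin]{Linton} M.~Linton. The geometry of subgroups of mapping tori of free groups. Preprint, 2025.

\bibitem[MS13]{MS} J.~M. Mackay and A.~Sisto. Embedding relatively hyperbolic groups in products of trees. \emph{Algebr. Geom. Topol.} 13 (2013).

\bibitem[Mac02]{Macura} N.~Macura. Detour functions and quasi-isometries. \emph{Q. J. Math.} 53 (2002).

\bibitem[MM00]{MM} H.~Masur and Y.~Minsky. Geometry of the complex of curves II: hierarchical structure. \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem[MP]{MP} Z.~Munro and H.~Petyt. Coarse obstructions to cocompact cubulation. arXiv:2407.09275.

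\bibitem[Mut]{Mutanguha} J.~P. Mutanguha. On polynomial free-by-cyclic groups. Preprint, 2024.

\bibitem[NR03]{NR} I.~Newman and Y.~Rabinovich. A lower bound on the distortion of embedding planar metrics into Euclidean space. \emph{Discrete Comput. Geom.} 29 (2003).

\bibitem[Pau01]{Pauls} S.~D. Pauls. The large scale geometry of nilpotent Lie groups. \emph{Comm. Anal. Geom.} 9 (2001).

\end{thebibliography}}
\end{document}
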